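\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\DD}{\mathbb D}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}\newcommand{\cZ}{\mathcal Z}\newcommand{\cH}{\mathcal H}
\newcommand{\sK}{\mathsf K}\newcommand{\sX}{\mathsf X}\newcommand{\sE}{\mathsf E}
\newcommand{\sV}{\mathsf V}\newcommand{\PT}{\mathsf{PT}}\newcommand{\DT}{\mathsf{DT}}
\newcommand{\ka}{\kappa}\newcommand{\ep}{\epsilon}
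\newcommand{\at}[1]{\langle #1\rangle}
\DeclareMathOperator{\Exp}{Exp}\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Quot}{Quot}

\begin{document}
\title{BPS State Counting on Rational Elliptic Surfaces in Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $sl_2\times sl_2$-character of the cohomology of the moduli space of stable one-dimensional sheaves on a rational elliptic surface, for every curve class of positive degree over the base. Hosono, Saito and Takahashi treated degree one. The answer is an explicit series which solves a recursion of Zamolodchikov type. It gives the BPS invariants in all genera, and also those of all del Pezzo surfaces.
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a rational elliptic surface with a section in a Calabi--Yau $3$-fold $X$, and let $F=-K_S$ be the class of a fibre. For $\beta\in H_2(S,\Z)$ with $\beta\cdot F>0$, let $M_\beta$ be the moduli space of stable one-dimensional sheaves of class $\beta$ and Euler characteristic $1$, with its support map $\pi_\beta:M_\beta\to|\beta|$. Following a proposal of Gopakumar and Vafa \cite{GV}, Hosono, Saito and Takahashi \cite{HST} consider the character of the relative Lefschetz action,
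$$
P_\beta(t_L,t_R)=\sum_{i,j}(-t_L)^i(-t_R)^j\dim H^j\bigl(|\beta|,{}^pR^i\pi_{\beta*}\Q[\dim M_\beta]\bigr).
$$
They define BPS invariants by $P_\beta(e^{\sqrt{-1}\lambda},1)=\sum_hn_h(\beta)(2\sin\frac\lambda2)^{2h}$. Their main theorem \cite[Theorems 4.7 and 4.10]{HST} concerns $\beta\cdot F=1$. If $C$ is a section, then
\begin{equation}\label{hst}
\sum_{g\ge0}P_{C+gF}\,Q^g=\prod_{n\ge1}\frac1{(1-Q^n)^8\prod_{\pm,\pm}(1-t_L^{\pm1}t_R^{\pm1}Q^n)} .
\end{equation}
We compute $P_\beta$ for all $\beta$ with $\beta\cdot F>0$, with no condition on the singular fibres or on the polarization.

Write $S$ as a blow-up of $\PP^2$, with line class $L$ and exceptional classes $E_1,\dots,E_9$. Put
$$f=L-E_1,\quad b=L-E_2,\quad e_1=L-E_1-E_2,\quad e_l=E_{l+1}\ \ (2\le l\le8).$$
A class $\beta$ is determined by the monomial
$$Q^\beta=a^{\beta\cdot F}\,p^{\beta\cdot f}\prod_{l=1}^8m_l^{\beta\cdot(e_l-f/2)}.$$
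Set $t_L=(t_1/t_2)^{1/2}$, $t_R=(t_1t_2)^{1/2}$, $[t]=t^{1/2}-t^{-1/2}$ and
$$
\cZ(a)=\Exp\Bigl(\sum_{\beta\cdot F>0,\ \beta\cdot f>0}\frac{P_\beta(t_L,t_R)}{[t_1][t_2]}\,Q^\beta\Bigr).
$$
Here $\Exp=\exp\sum_k\frac1k\Psi_k$, where $\Psi_k$ raises each of $t_i^{1/2},m_l^{1/2},a,p$ to the $k$-th power. The classes with $\beta\cdot f=0$ are elementary, see \eqref{vert}.

For a triple $\alpha=(r,s,\ep)$ with integers $r,s\ge1$ and $\ep=\pm1$, put
$$
I=\{\tfrac{1-r}2,\tfrac{3-r}2,\dots,\tfrac{r-1}2\}\times\{\tfrac{1-s}2,\tfrac{3-s}2,\dots,\tfrac{s-1}2\},\qquad
J=\{1-r,\dots,r\}\times\{1-s,\dots,s\},
$$
$$
R_\alpha=-\frac{\ep\,p^{rs}}2\cdot
\frac{\prod_{l=1}^8\prod_{(i,h)\in I}\bigl(m_l^{1/2}-\ep\,m_l^{-1/2}t_1^it_2^h\bigr)}
{\prod_{(i,h)\in J\setminus\{(0,0),(r,s)\}}[t_1^it_2^h]} .
$$
Let $x=a+a^{-1}$. Let $x_\alpha$ and $x'_\alpha$ be its values at $a_\alpha=\ep t_1^{r/2}t_2^{s/2}$ and $a'_\alpha=\ep t_1^{r/2}t_2^{-s/2}$.

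\begin{thm}\label{main}
Let $S$ be the blow-up of $\PP^2$ in nine points, possibly infinitely near, of a smooth cubic; for instance, any rational elliptic surface with a section. Then the coefficient of each power of $p$ in $\cZ(a)$ is a rational function of $x$, and
\begin{equation}\label{rec}
\cZ(a)=1+\sum_\alpha\frac{R_\alpha}{x-x_\alpha}\,\cZ(a'_\alpha).
\end{equation}
Equivalently,
\begin{equation}\label{closed}
\boxed{\ \cZ(a)=1+\sum_{N\ge1}\ \sum_{\alpha_1,\dots,\alpha_N}
\frac{R_{\alpha_1}R_{\alpha_2}\cdots R_{\alpha_N}}
{(x-x_{\alpha_1})(x'_{\alpha_1}-x_{\alpha_2})\cdots(x'_{\alpha_{N-1}}-x_{\alpha_N})}.\ }
\end{equation}
\end{thm}

Only finitely many terms contribute to each power of $p$. Thus \eqref{closed} gives every $P_\beta$ and every $n_h(\beta)$. By Proposition \ref{moduli}(iii), it does the same for every class on every del Pezzo surface.

The proof has three steps:
\begin{enumerate}
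\item[(i)] deform $S$ to a very general blow-up;
\item[(ii)] show that $\cZ$ counts chains of sheaves on $S$;
\item[(iii)] find the poles and residues of this count from two reflections attached to the conic bundle $|f|$.
\end{enumerate}
Section 2 collects general tools. Sections 3, 4 and 5 carry out the three steps, and Section 6 works out the first cases.

Yoshioka \cite{Yo} computed Euler numbers in the case $\beta\cdot F=2$, and Zhao \cite{Z2} has recently combined \eqref{hst} with sums over Mordell--Weil lattices. Zhao \cite{Z1} also proved the correspondence between the characters $P_\beta$ and stable pairs for local del Pezzo surfaces, extending the Macdonald formula of \cite{MY,MiS}. Step (ii) is a counterpart of this for $K_S^2=0$. Our proof is different and is modelled on the support theorems of \cite{Ngo,MS}.

In physics, $\cZ$ should be a partition function of E-strings, or of five-dimensional $SU(2)$ gauge theory with eight flavours; see \cite{HKP,KKLPV} for predictions. We do not prove that \eqref{closed} equals the contour integrals of \cite{KKLPV}. Recursions of the shape \eqref{rec} go back to Zamolodchikov \cite{Za} and are known for various Nekrasov functions \cite{Ya,SB}. The series $\tau$ in Section 5 resembles the tau functions of \cite{BGM}, and wall-crossing by re-expansion of rational functions appears in \cite{BCR}.

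\section{Hodge modules and Hall identities --- general theory}

\subsection{Grothendieck groups}
For a variety $B$, let $\sK(B)$ be the complexified Grothendieck group of mixed Hodge modules on $B$ \cite{Sa}, with a square root $\ka$ of $q=[\Q(-1)]$ adjoined. The simple Hodge modules and their products with $\ka$ form a basis, and $\ka$ has weight $1$. Verdier duality $\DD$ acts $\C$-linearly, inverts $\ka$, and commutes with proper direct images. A variety $Y$ over $B$ has a class $[Y]$, the compactly supported direct image of $\Q_Y$. A stack of finite type with affine stabilizers has a class in $\sK(B)\otimes\C(\ka)$.

Let $Z\subset B$ be closed and irreducible. A class $\xi$ restricts to a virtual polarizable variation of Hodge structure $\xi_Z$ at the generic point of $Z$. Each of our arguments involves countably many pure variations, including $\Q(1)$. Let $\mathbf G$ be the complex Tannaka group of the semisimple category they generate, taken at a very general point of $Z$. Let $\Gamma\subset\mathbf G$ consist of the elements which preserve the Hodge decompositions and fix $\Q(1)$. For $\sigma\in\Gamma$ put
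$$\sE_\sigma(\xi)=\sum_{i,j}\operatorname{tr}(\sigma\mid\xi_Z^{i,j})\,u^iv^j,\qquad \sE_\sigma(\ka)=(uv)^{1/2}.$$

\begin{lem}\label{tannaka}
If $\sE_\sigma(\xi)=0$ for all $\sigma\in\Gamma$, then $\xi_Z=0$.
\end{lem}

\begin{proof}
Even and odd powers of $\ka$ can be treated separately. Let $h:\Gm^2\to\mathbf G$ be the Hodge bigrading. The character of $\xi_Z$ vanishes on its centralizer $\mathbf L=\Gamma\cdot\operatorname{im}h$. Along a loop in $Z$ the homomorphism $h$ moves continuously, so it stays in one $\mathbf G^\circ$-conjugacy class. Monodromy meets every component of every algebraic quotient of $\mathbf G$, hence so does $\mathbf L$. In such a quotient, for $\sigma\in\mathbf L$ and general $(u,v)$, the operator $\operatorname{Ad}(\sigma h(u,v))-1$ is invertible on $\operatorname{Lie}\mathbf G/\operatorname{Lie}\mathbf L$. So the conjugates of $\mathbf L$ are dense, and the character is zero.
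\end{proof}

\begin{lem}\label{pure}
Suppose that $\DD\xi=\xi$ and that $\xi_Z$ has weights $\le-\dim Z$ for every $Z$. Then $\xi$ is a combination of basis elements of weight $0$.
\end{lem}

\begin{proof}
Otherwise let $Z$ be maximal among the supports of constituents of nonzero weight. By duality some constituent with support $Z$ has positive weight. Such constituents contribute linearly independent variations of weight $>-\dim Z$ to $\xi_Z$. Constituents with larger support have weight $0$ and contribute only weights $\le-\dim Z$. This is a contradiction.
\end{proof}

\subsection{Chains}
Let $S$ be a smooth projective rational surface and $K=K_S$. Introduce symbols $\sX(G)$, depending only on the class of $G$ in $K_0(S)$, with
$$\sX(G)\,\sX(G')=q^{-\chi(G',G)}\,\sX(G\oplus G').$$
Let $\cA$ be the heart of a bounded t-structure on $D^b(S)$ such that $\cO_S\in\cA$ and $\otimes K^{-1}$ is right exact. By Serre duality, $\Ext^i$ vanishes on $\cA$ for $i>2$. For $\cC\subset\cA$ put
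$$A^V_\cC=\int_{G\in\cC}q^{\hom(V,G)}\,\sX(G),\qquad A_\cC=A_\cC^0 .$$
The integral means the class of the moduli stack with the indicated weight. In our applications the objects of each class form a stack of finite type, and each class has finitely many decompositions into classes of nonzero objects.

The stack of extensions of $G'$ by $G$ has class
\begin{equation}\label{ext}
q^{\operatorname{ext}^1(G',G)-\hom(G',G)}=q^{-\chi(G',G)}\,q^{\hom(G\otimes K^{-1},G')}.
\end{equation}
Suppose that $\cC$ consists of the extensions of objects of $\cC''$ by objects of $\cC'$, that this filtration is unique, and that $\Ext^2(\cC'',\cC')=0$. Then
\begin{equation}\label{prod}
A_\cC=A_{\cC'}A_{\cC''},\qquad\text{and}\qquad A^\cO_\cC=A^\cO_{\cC'}A^\cO_{\cC''}\ \text{ if }H^1(\cC')=0\text{ or }H^0(\cC'')=0 .
\end{equation}

\begin{defn}
A \emph{chain} in $\cA$ is a sequence of objects $G_0,G_1,\dots$, almost all zero, with morphisms $\cO_S\to G_0$ and $G_i\otimes K^{-1}\to G_{i+1}$, none of which factors through a proper subobject of its target. A \emph{pure chain} is such a sequence of pure one-dimensional sheaves in which, instead, the morphisms have zero-dimensional cokernels.
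\end{defn}

\begin{lem}\label{hall}
Let $\cC$ be closed under quotients and extensions. Then
$$A^\cO_\cC=\Bigl(\int_{\rm chains}\sX(G_0)\sX(G_1)\cdots\Bigr)A_\cC$$
in any range of classes, closed under taking summands, in which the terms of all chains lie in $\cC$. The same holds for pure chains, if $\cC$ is a category of pure one-dimensional sheaves closed under pure quotients and extensions.
\end{lem}

\begin{proof}
Factor $V\to G$ through its image $G_0$, or through its saturated image in the pure case. By \eqref{ext},
$$A^V_\cC=\int_{V\to G_0}\sX(G_0)\,A_\cC^{G_0\otimes K^{-1}}.$$
Now iterate.
\end{proof}

This use of Serre duality is in the spirit of \cite{MoS}.

\section{D-brane moduli spaces}

Let $S$ be as in Theorem \ref{main}, and let $D$ be the proper transform of the cubic. Its class $F=-K$ is nef. A pure one-dimensional sheaf with $\chi=1$ is semistable, for any polarization, if and only if all its nonzero quotients have $\chi\ge1$. It is then stable.

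\begin{prop}\label{moduli}
Let $\beta\cdot F>0$.
\begin{enumerate}
\item[(i)] $M_\beta$ is empty, or smooth and projective of dimension $\beta^2+1$. If $S\subset X$, every stable sheaf on $X$ with $\chi=1$ and support cycle in $|\beta|$ is an $\cO_S$-module.
\item[(ii)] $P_\beta$ does not depend on the nine points.
\item[(iii)] Let $e\ne\beta$ be a $(-1)$-curve. If $\beta\cdot e<0$, then $M_\beta$ is empty. If $\beta\cdot e=0$, then $M_\beta$ is the corresponding moduli space for the contraction of $e$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $G$ be stable, and let $N$ be $K$ or $\cO_X(S)$. Suppose that $G\to G\otimes N$ has image $G'\ne0$. Then $\chi(G'\otimes N^{-1})\ge\chi(G')\ge1$, so the subsheaf $G'\otimes N^{-1}$ is all of $G$. This gives $1\ge1+\beta\cdot F$, which is false. The case $N=K$ shows $\Ext^2(G,G)=0$. The other case shows that the equation of $S$ kills $G$.

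(ii) By (i), the spaces $M_\beta$ form a smooth projective family over $D^9$. The class $\eta=c_1(\pi_\beta^*\cO(1))$ comes from the determinant line bundle attached to a point of $S$, so it is locally constant. By the decomposition and hard Lefschetz theorems \cite{BBD}, the $i$-th perverse direct image accounts for exactly those Jordan blocks of $\eta$ which are centred in degree $\dim M_\beta+i$. So the graded $\Q[\eta]$-module $H^*(M_\beta)$ determines $P_\beta$.

(iii) For $G\in M_\beta$, stability gives $\Hom(G,\cO_e(-1))=0=\Hom(\cO_e,G)$. Hence $\beta\cdot e=\operatorname{ext}^1(G,\cO_e(-1))$. If this is zero, then $G=\rho^*G'$ for a pure sheaf $G'$ on the contraction $\rho$. Pull-back preserves pure quotients and $\chi$. Conversely, a quotient $G''\neq0$ of $\rho^*G'$ has $R^1\rho_*G''=0$, and $G'\to\rho_*G''$ is nonzero with finite cokernel. So $G'$ is stable if and only if $\rho^*G'$ is.
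\end{proof}

By (i), $P_\beta$ is the character which defines the local BPS invariants of \cite{HST}.

\emph{From now on the nine points are very general.} Then $\operatorname{Pic}S\to\operatorname{Pic}D$ is injective. So $K|_D$ is not torsion, and $C\cdot F>0$ for every integral curve $C\neq D$. The pencil $|f|$ is a conic bundle $\varpi:S\to\PP^1$ with eight singular fibres $e_l\cup(f-e_l)$.

If $\beta\cdot f=0$, a section of $G\in M_\beta$ has image $\cO_C$ with $\chi(\cO_C)=(C\cdot F-C^2)/2\ge1$, so $G=\cO_C$. The only nonzero characters with $\beta\cdot f=0$ are therefore
\begin{equation}\label{vert}
P_{e_l}=P_{f-e_l}=1,\qquad P_f=-t_R-t_R^{-1}.
\end{equation}

We shall use two hearts of the kind studied in \cite{VdB}. Put $e=\sum e_l$, and $G\at L=R\varpi_*(G(-L))$ for a divisor $L$. The bundles $\cO\oplus\cO(e)\oplus\cO(b)$ and $\cO\oplus\cO(b)\oplus\cO(b-e)$ are tilting generators relative to $\varpi$. They define the hearts
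\begin{align*}
\cA_0&=\{G:\ G\at0,\ G\at e,\ G\at b\text{ are sheaves}\},\\
\cA_1&=\{G:\ G\at0,\ G\at b,\ G\at{b-e}\text{ are sheaves}\}.
\end{align*}
Both are tilts of $\operatorname{Coh}S$, and their objects satisfy $\varpi_*\cH^{-1}(G)=0$. Since $K^{-1}$ is $\varpi$-generated, $\otimes K^{-1}$ is right exact for both.

The endomorphism algebras of the two generators are triangular. Their diagonal blocks are $\cO_{\PP^1}$ and the hereditary order $\varpi_*\mathcal End(\cO\oplus\cO(e))$. So an object of $\cA_\delta$ consists of a module $R$ over this order, a coherent sheaf $\cE$ on $\PP^1$, and a morphism
\begin{equation}\label{triple}
\cE\to\cV(R)\quad(\delta=0),\qquad\qquad\cV(R)\to\cE\quad(\delta=1).
\end{equation}
The functor $\cV$ depends on $\delta$. It is exact, because torsion-free modules over a hereditary order are locally projective. We take $\cE=G\at b(3)$ for $\delta=0$ and $\cE=G\at0$ for $\delta=1$. The objects with $R=0$ are then
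$$\iota\cE=\varpi^*\cE\otimes\cO(e-b-3f)[1]\quad(\delta=0),\qquad\qquad\iota\cE=\varpi^*\cE\quad(\delta=1).$$
We identify $R$ with the object having $\cE=0$.

\section{Relative Lefschetz action and pure chains}

Addition of divisors is a finite morphism. It makes $\prod_\beta\sK(|\beta|)((z))$ a $\lambda$-ring in which $\ka$ and $z$ are line elements, and its operations commute with $\DD$. In this section we integrate over the support map, with $\sX(G)=(-\ka)^{-c_1(G)^2}z^{\chi(G)}$. Put
$$\PT=\int_{\text{pure chains}}\sX(G_0)\sX(G_1)\cdots,\qquad\Log\PT=\sum_\beta\cL_\beta(z).$$
Fix an effective class $\beta$ with $n=\beta\cdot F>0$. Let $\mathcal P^i$ be the class of ${}^pR^i\pi_{\beta*}\Q[\dim M_\beta]$, multiplied by the power of $\ka$ which makes its weight $0$.

\begin{thm}\label{mac}
$\displaystyle\cL_\beta(z)=\frac{-\ka z}{(1-z)(1-qz)}\sum_i(-\ka z)^i\,\mathcal P^i$.
\end{thm}

We need three propositions. The first follows the method of \cite{T1,Br}.

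Fix a polarization $H$ and put $d=H\cdot\beta$. For an interval $\mathsf I$, let $A_{\mathsf I}$ be the series of pure sheaves with Harder--Narasimhan slopes in $\mathsf I$. Since $-K$ is nef, \eqref{prod} applies to Harder--Narasimhan filtrations. So the $\beta$-part of $\Log A_{\mathsf I}$ is $\sum_{\chi/d\in\mathsf I}\Omega_\chi z^\chi$, with $\Omega_\chi$ independent of $\mathsf I$. The functors $\otimes H$ and $G\mapsto G^\vee=\mathcal Ext^1(G,K)$ give $\Omega_\chi=\Omega_{\chi+d}=\Omega_{-\chi}$.

Put $B_\chi=(\ka^{-1}-\ka)\Omega_\chi$. Then
\begin{equation}\label{B1}
B_1=(-\ka)^{-\beta^2-1}[M_\beta]=\sum_i(-\ka)^i\,\mathcal P^i .
\end{equation}

\begin{prop}\label{rat}
$\cL_\beta$ is a rational function, invariant under $z\mapsto1/(qz)$. For $\chi\gg0$ its coefficient of $z^\chi$ is $(q^\chi-1)\Omega_\chi$. Moreover $B_\chi\in\sK(|\beta|)$.
\end{prop}

\begin{proof}
Take $\nu\gg0$ and consider only classes $\le\beta$. The terms of pure chains have slopes $\ge-\nu$, and sheaves with slopes $>\nu$ have $H^1=0$. Lemma \ref{hall} and \eqref{prod} give
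$$\PT\cdot A_{[-\nu,\infty)}(z)=A_{(\nu,\infty)}(qz)\cdot A^\cO_{[-\nu,\nu]}(z).$$
This gives the coefficients for $\chi\gg0$. It also gives the identity of rational functions
$$\cL_\beta=\bigl(\Log A^\cO_{[-\nu,\nu]}\bigr)_\beta+\sum_{\chi>\nu d}\Omega_\chi\bigl((qz)^\chi+z^{-\chi}\bigr).$$
The first term is a Laurent polynomial. It is invariant because $h^0(G^\vee)=h^0(G)-\chi(G)$.

For the last claim we may assume $\chi>0$. Replace $H$ by $H+\varepsilon F$ with $\varepsilon>0$ small and rational. In classes $\le\beta$ this only refines the semistable sheaves of slope $\chi/d$ by further Harder--Narasimhan filtrations, so $\Omega_\chi$ is unchanged. Now all stable factors of a semistable sheaf of class $(\beta,\chi)$ have the same ratio $c_1\cdot F/c_1\cdot H>0$. As in Proposition \ref{moduli}(i), $\Ext^2$ vanishes between such stable sheaves. They generate a category of homological dimension one with symmetric Euler form. For such a category, Meinhardt \cite[Theorem 1.1]{Me} proves that $B_\chi$ is the direct image of the normalized intersection complex of the closure of the stable locus. In particular it has no denominator.
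\end{proof}

\begin{prop}\label{dual}
The coefficients of $\PT$ as a series in $\ka z$ are self-dual. Hence so are those of $\cL_\beta$, and so are the $B_\chi$.
\end{prop}

\begin{proof}
Let $P$ be the moduli space of stable pairs on the total space of $K$, with any given curve class and Euler characteristic $\chi$. Every compact curve in this $3$-fold lies in the zero section, so $P$ is projective. It has a support map $\rho$, invariant under scaling of the fibres of $K$. The fixed locus $P^0$ parametrizes the pure chains, by $G=\bigoplus G_i$.

By \cite[Theorem 4.1.3]{T2}, $P$ is open in the classical truncation of the $(-1)$-shifted cotangent stack of the derived stack of pairs $(G,\cO_S\to G)$ on $S$. The sheaves $G$ which occur are generically generated by the $K^{-i}$ with $i\ge0$, so they lie in $\cA_1$. By \eqref{triple}, such a pair is a morphism $\cV(R)\oplus\cO\to\cE$. The stack of $(R,\cE)$ is smooth. A sufficiently large bounded open part of it is a quotient by a product of general linear groups. There we represent $R\Hom(\cV(R)\oplus\cO,\cE)$ by a map of vector bundles $\partial:U_0\to U_1$.

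Thus $P$ is the critical locus of $\varphi(s,\xi)=\langle\xi,\partial s\rangle$ on an invariant open substack $Y\subset U_0\oplus U_1^\vee$. The group $\Gm$ scales $\xi$, so $\varphi$ has weight one. Put $N=\dim Y$, $Y_\varphi=\varphi^{-1}(0)$ and
$$\Phi=q^{N-1}\DD[Y_\varphi]-[Y_\varphi].$$
This class is supported on $P$.

Near a point of $P^0$ we may replace $Y$ by an invariant slice. This is a smooth $\Gm$-variety, \'etale over $Y$, whose critical locus is a Zariski neighbourhood of the point in $P$. It exists because equivariant vector bundles on $P$ are equivariantly trivial near fixed points. Let $Y^0$ be its fixed locus, and let $d_\pm$ be the numbers of positive and negative tangent weights. Let $L^\pm$ denote integration over the attracting and repelling fibres.

The function $\varphi$ vanishes on the repelling fibres. On an attracting fibre it is a linear form in the coordinates of weight one, and this form is zero exactly over $P^0$. Hence
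$$L^-[Y_\varphi]=q^{d_-}[Y^0],\qquad L^+[Y_\varphi]=q^{d_+-1}\bigl([Y^0]+(q-1)[P^0]\bigr).$$
Braden's theorem \cite{Bra} says that $\DD L^\pm=L^\mp\DD$ on equivariant objects. It gives
$$L^+\Phi=(1-q)\,q^{d_+-1}[P^0],\qquad L^-\Phi=(1-q)\,q^{N-d_+-1}\DD[P^0].$$
These identities hold Zariski locally on $P^0$, hence globally. Since $P$ is projective, $\rho_*L^+\Phi=\rho_*\Phi=\rho_*L^-\Phi$. Therefore $\rho_*(\ka^{2d_+-N}[P^0])$ is self-dual.

The number $2d_+-N$ counts weights $\ge1$ with sign $+$ and weights $\le0$ with sign $-$. A weight $i$ of $U_1$ gives a tangent weight $1-i$, which has the opposite sign. So we may count in the virtual tangent space $R\Gamma(G)-R\Hom(G,G)$ of the stack of pairs, where $G_i$ has weight $-i$. Since $\chi(G_i,G_j)$ is symmetric, the result is $-\chi-\sum_ic_1(G_i)^2$. Finally, the sign $(-1)^{\sum c_1(G_i)^2}=(-1)^{c_1(G)\cdot F}$ is constant on $P^0$.
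\end{proof}

Let $Z\subset|\beta|$ be closed and irreducible, with very general member $C$. Let $\tilde C$ be the normalization of $C_{\rm red}$, and put $g=h^{1,0}(\tilde C)$. An element $\sigma\in\Gamma$ permutes the components of $C$. Let $c_1,\dots,c_g$ be its eigenvalues on $H^{1,0}(\tilde C)$, and put
$$\Pi^+_C=\prod_j(1-c_juz),\qquad\Pi_C=\Pi_C^+\prod_j(1-c_j^{-1}vz).$$

\begin{prop}\label{local}
{\rm(i)} The coefficient of $z^\chi$ in $\sE_\sigma(\cL_\beta)$ has degree $\le\chi-n/2$ in $u$, and also in $v$.

{\rm(ii)} $\Pi_C$ divides the Laurent polynomial $\sE_\sigma\bigl((1-z^d)(1-q^dz^d)\cL_\beta\bigr)$.
\end{prop}

\begin{proof}
A pure chain is determined by the stable pairs $\cO_S\to G_i\otimes K^i$. Let $C_0\ge C_1\ge\cdots$ be their support divisors, and let $\ell_i$ be the lengths of their cokernels. Then
$$\chi(G_i)=-\tfrac12C_i^2+(i+\tfrac12)\,C_i\cdot F+\ell_i .$$
Stable pairs on $C_i$ are parametrized by $\operatorname{Hilb}^{\ell_i}(C_i)$ \cite[Appendix B]{PT}. The punctual Hilbert scheme $H_\ell$ of the plane is irreducible of dimension $\ell-1$ \cite{Bri} and has an affine paving \cite{ES}. So the chains with given $C_i,\ell_i$ form a space of dimension $\le\sum\ell_i$. Thus $\PT$ satisfies the estimate in (i). Products and Adams operations preserve it, which proves (i).

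For (ii) we use an Euler product, in the spirit of \cite{Mel}.

\emph{Step 1. The punctual Hilbert schemes of a fixed plane curve germ have dimension $\le(1-\varepsilon)\ell$ for some $\varepsilon>0$.} Let the germ be given by a Weierstrass polynomial $w(x,y)$ of degree $m$ in $y$, with Puiseux roots $y_i$. Suppose $N=\lfloor\ell/m^2\rfloor\ge1$, and apply the automorphisms $y\mapsto y+h(x)$ with $h\in x\C[x]$ and $\deg h<N$. If an ideal of colength $\ell$ contains $w(x,y+h)$ and $w(x,y+h')$, then
$$\ell\le\sum_{i,j}\operatorname{ord}_x(y_i-y_j-h+h').$$
Some summand is then $\ge N$, which leaves finitely many possibilities for $h-h'$. So the product of our Hilbert scheme with $\mathbb A^{N-1}$ maps to $H_\ell$ with finite fibres. The dimension is therefore at most $\ell-\max(1,\lfloor\ell/m^2\rfloor)$.

\emph{Step 2. The factor at a general point.} Let $C_i=\{y^{\lambda_i}=0\}$ with $\lambda_0>0$. Write $\Exp(\sum f_kz^k)$ for the series of Hodge polynomials of the chains with cokernels at the origin, graded by $k=\sum\ell_i$. If two of the $\ell_i$ are nonzero, the dimension is $\le k-2$. If only $\ell_i$ is nonzero, the space is the punctual Hilbert scheme of $\{y^{\lambda_i-\lambda_{i+1}}=0\}$. This is either $H_k$ or of dimension $\le k-2$. Hence $f_k$ is an integer multiple of $(uv)^{k-1}$ modulo terms of $u$-degree $\le k-2$, and $f_1$ is a positive integer. By Step 1, $\deg_uf_k\le(1-\varepsilon)k$.

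\emph{Step 3. The Euler product.} Work over the valued field $\C(v^{1/2})((u^{-1/2}))$. Call a series \emph{admissible} if it is the product of a power of $z$, a series convergent on $|uz|\le1$, and finitely many factors $(1-cu^kv^jz^k)^{-1}$ with $c\in\C$ and $j,k>0$. Admissible series form a ring. They have no poles at the zeros of $\Pi^+_C$.

Only $\sigma$-invariant sequences $(C_i)$ contribute to $\sE_\sigma(\PT)$ at $C$. For such a sequence choose, over its field of definition, a dense open subset of the smooth locus of $C_{\rm red}$ along which coordinates as in Step 2 exist. Sort the chains by the supports of their cokernels. By the geometric description of the power structure \cite{GLM}, the contribution is a monomial times
$$r(z)\prod_U\Exp\Bigl(\sE_\sigma(U)\sum_kf_{U,k}\,z^k\Bigr).$$
Here $U$ runs over the $\sigma$-orbits of components of the open subset, and the eigenvalues of $\sigma$ are treated as line elements. The series $r(z)$ accounts for the finitely many remaining points, and converges on $|uz|\le1$ by Step 1.

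The rest is a product of factors $(1-cu^iv^jz^k)^{\pm1}$ with $i\le\min(k,(1-\varepsilon)k+1)$. Those with $i<k$ converge to a unit. Those with $i=k$ are finite in number. By Step 2 they have $j>0$, except for the factors $\det(1-\sigma uz\mid H^{1,0}(\tilde U))^{f_{U,1}}$, where $\tilde U$ is the smooth completion of $U$. So $\sE_\sigma(\PT)$ at $C$ is $\Pi^+_C$ times an admissible series.

\emph{Step 4. The logarithm.} We have $\Log=\sum_k\frac{\mu(k)}k\Psi_k\log$. So $\sE_\sigma(\cL_\beta)$ is a linear combination of products of series $\sE_{\sigma^k}(\PT)(u^k,v^k,z^k)$. In each product these are taken at $\sigma^k$-invariant curves $C'$ whose $\sigma$-translates together cover $C$. Then $H^{1,0}(\tilde C)$ is a quotient of the representation induced from $\bigoplus H^{1,0}(\tilde C')$. Hence $\Pi_C^+$ divides $\prod_{C'}\det(1-\sigma^ku^kz^k\mid H^{1,0}(\tilde C'))$.

By Step 3, $\sE_\sigma(\cL_\beta)/\Pi_C^+$ is admissible, so $\Pi^+_C$ divides the polynomial in (ii). The symmetry $z\mapsto1/(qz)$ gives the other half of $\Pi_C$.
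\end{proof}

\begin{proof}[Proof of Theorem \ref{mac}]
A family of integral curves $C'\ne D$ of geometric genus $g'$ has dimension at most $h^0(\tilde C',K_{\tilde C'}\otimes K^{-1})=g'+C'\cdot F-1$ \cite{AC}. The last bound also holds for the rigid curve $D$. Summing over components,
\begin{equation}\label{severi}
\dim Z\le g+n-1,\quad\text{with equality only if $C$ is integral.}
\end{equation}

We first show that $B_\chi$ is independent of $\chi$. Suppose that $\xi=\sum_{\chi\bmod d}\zeta^\chi B_\chi$ is nonzero for some $\zeta\ne1$ with $\zeta^d=1$. Let $Z$ be maximal among the supports of its constituents. By Lemma \ref{tannaka}, $\sE_\sigma(\xi)\neq0$ for some $\sigma$.

Self-duality gives $\xi_Z^\vee=q^{\dim Z}\xi_Z$. Apply Proposition \ref{local}(i) to $\sigma$ and $\sigma^{-1}$. It shows that the exponents of $u$ in $\sE_\sigma(\xi)$ lie between $\frac{n-1}2-\dim Z$ and $\frac{1-n}2$. On the other hand, put $z=\zeta/q$ in Proposition \ref{local}(ii). It shows that $\prod_j(1-\zeta/(c_ju))$ divides $(1-(uv)^{-d})\sE_\sigma(\xi)$, and hence divides $\sE_\sigma(\xi)$. Therefore $g\le\dim Z+1-n$, and $C$ is integral by \eqref{severi}.

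Over integral curves, the compactified Jacobians of different degrees are \'etale locally isomorphic. The isomorphisms are unique up to the connected group $\operatorname{Pic}^0$, which acts trivially on cohomology. So $(B_\chi)_Z$ is independent of $\chi$ and $\xi_Z=0$, a contradiction.

By Propositions \ref{rat} and \ref{dual} we can now write
$$\Lambda(z):=\frac{(1-z)(1-qz)}{-\ka z}\,\cL_\beta=\sum_i\Lambda_i(\ka z)^i .$$
This is a finite sum with $\Lambda_i=\Lambda_{-i}=\DD\Lambda_i$ and $\Lambda(1)=B_1$. For any $Z$ and $\sigma$, Proposition \ref{local}(ii) gives
$$\sE_\sigma(\Lambda)=\Pi_C\cdot(\ka z)^{-g}\sum_iN_i(\ka z)^i,\qquad N_i=N_{-i}.$$
Give $u,v,z$ the degrees $1,0,-1$. The left side has degree $\le\frac{1-n}2$ by Proposition \ref{local}(i), and $\Pi_C\cdot(\ka z)^{-g}$ has degree $\frac g2$. Taking $i\le0$ we get $\deg_uN_i\le\frac12(1-n-g)$, and likewise for $v$.

The coefficients of $\Pi_C$ as a polynomial in $\ka z$ have total degree $0$ in $u,v$. By Lemma \ref{tannaka} and \eqref{severi}, $(\Lambda_i)_Z$ therefore has weights $\le1-n-g\le-\dim Z$. By Lemma \ref{pure}, $\Lambda_i$ has weight $0$. Comparing weights in $\sum\ka^i\Lambda_i=B_1$ and \eqref{B1} gives $\Lambda_i=(-1)^i\mathcal P^i$.
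\end{proof}

\section{Counting chains on the conic bundle}

We now replace all classes by their weight polynomials in $\ka$. Put $t_1^{1/2}=z^{1/2}$ and $t_2^{1/2}=\ka^{-1}z^{-1/2}$. Then
$$t_L=\ka z,\qquad t_R=\ka^{-1},\qquad\frac1{[t_1][t_2]}=\frac{-\ka z}{(1-z)(1-qz)}.$$
For $G$ of rank $0$ and class $\beta$, identify $\sX(G)$ with $(-\ka)^{-\beta^2}Q^\beta z^{\chi(G)}$. The element $\Xi=\sX(\cO_S)$ satisfies $\Xi a=qa\,\Xi$ and commutes with $z,p,m_l$. Put
$$m=\prod_lm_l,\qquad\sV(a)=(1+q)a^2-\ka a\sum_l(m_l+m_l^{-1}).$$

Let $\DT(a)$ be the integral over chains of rank $0$ in $\operatorname{Coh}S$. These are the sequences $G_i=\cO_{Z_i}\otimes K^{-i}$ for subschemes $S\supsetneq Z_0\supset Z_1\supset\cdots$. Apply \eqref{prod} to the maximal zero-dimensional subsheaf and use Lemma \ref{hall}. This shows that $\DT$ is $\PT$ times a series in $z$ alone. Theorem \ref{mac} and \eqref{vert} now give
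\begin{equation}\label{DT}
\DT(a)=c\cdot\Exp\Bigl(\frac{z\,\sV(a)}{(1-z)(1-qz)}\Bigr)\cZ(a),
\end{equation}
where $c$ is an invertible series in $z,p$, independent of $a$.

\subsection{Difference operators}
Let $T$ be the shift $y\mapsto-\ka y$. Consider finite sums $\sum c_i(y)T^i$ with rational coefficients, in which all $i$ have the same parity. Call such an operator \emph{symmetric} if $c_{-i}(y^{-1})=c_i(y)$ and it preserves the polynomials in $y+y^{-1}$. Products of symmetric operators are symmetric. As in \cite{GKV}, they have the following property.
\begin{quote}
$(*)$ Away from $0$ and $\infty$, the poles of $c_i$ are simple. Each lies at a point with $y^2q^{(i+i')/2}=1$, for some $i'\neq i$ of the same parity, and $c_i+c_{i'}$ is regular there.
\end{quote}
Indeed, the functions $T^i(y+y^{-1})$ take equal values only in pairs, at these points, where their difference has a simple zero. So $(*)$ follows by applying the operator to polynomials with prescribed jets.

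Fix $\delta\in\{0,1\}$, and put $w=y^2$ and $\Theta=T^{-1}(1-w)$. We represent $a$ and $\Xi$ by
\begin{equation}\label{rep}
\begin{aligned}
\delta=0:&\qquad a=y^{-1},&&\Xi=-qzp\,m^{1/2}\,\Theta^2,\\
\delta=1:&\qquad a=z^{-1/2}y,&&\Xi=-\Theta^{-2}.
\end{aligned}
\end{equation}
In both cases $\sX(\iota\cO_{\rm pt})=w$ and
$$\sX(\iota\cO(k))=-(qw)^k\Theta^{-2}=\frac{-(qw)^k}{(1-w)(1-qw)}\,T^2 .$$
For a coherent sheaf $\cW$ on $\PP^1$ of rank $\rho$ and degree $k$, put
$$\Quot(\cW)=\int_{\cW\twoheadrightarrow\cE}\sX(\iota\cE),\qquad N_\cW=y^{\rho-k}\Theta^\rho .$$
Checking on $\cE=\cO$ and $\cE=\cO_{\rm pt}$ gives
\begin{equation}\label{comm}
N_\cW\,\sX(\iota\cE)=q^{-\chi(\cW,\cE)}\,\sX(\iota\cE)\,N_\cW .
\end{equation}
The next lemma is a form of the functional equation for Eisenstein series on $\PP^1$; compare \cite{Ka}.

\begin{lem}\label{eis}
The operator $N_\cW\Quot(\cW)$ is symmetric.
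\end{lem}

\begin{proof}
For $\cW=\cO(k)$, the torsion quotients contribute $1/((1-w)(1-qw))$ to $\Quot(\cW)$. The operator is therefore $(y^{-1}-y)^{-1}(y^{-k}T^{-1}-y^kT)$, which is symmetric. A torsion sheaf is isomorphic to its dual, so it gives a polynomial in $y+y^{-1}$.

Suppose $\Ext^1(\cW,\cW')=0$. A quotient of $\cW\oplus\cW'$ induces quotients $\cE$ of $\cW$ and $\cE'$ of $\cW'$. The fibre of this construction is $\Hom(\ker(\cW\to\cE),\cE')$, of dimension $\chi(\cW,\cE')-\chi(\cE,\cE')$. By \eqref{comm},
$$\Quot(\cW\oplus\cW')=N_\cW^{-1}\Quot(\cW')\,N_\cW\Quot(\cW).$$
The lemma follows by induction, splitting off a line bundle of least degree.
\end{proof}

\subsection{Two reflections}
Write
$$\tau^\delta=\int_{\text{chains in }\cA_\delta}\sX(G_0)\sX(G_1)\cdots=\sum_{j\in\Z}\tau_j^\delta(a)\,\Xi^j .$$
We regard the $\tau_j^\delta$ as functions of $a$ over an algebraically closed complete non-archimedean field. We choose the field to contain $\C(\ka)$, trivially valued, and independent variables $z,m_l$ with the monomial valuation
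$$|z|<1,\qquad|m_l|=|z|^{-1/4}.$$
Analytic statements refer to each power of $p$ separately. For $k<0$, the product $\prod_{i=1}^k$ means the inverse of $\prod_{i=k+1}^0$. Put
\begin{gather*}
\mu_j=\prod_{l=1}^8\prod_{i=1}^j(1-\ka q^{-i}m_l/a),\\
\psi_j^0=(-qzp\,m^{1/2})^j\,\tau^0_j\prod_{i=1}^{2j}(1-q^{-i}a^{-2}),\qquad
\psi_j^1=(-1)^j\,\tau_j^1\prod_{i=1}^{2j-1}(1-q^iza^2)^{-1}.
\end{gather*}

\begin{prop}\label{walls}
{\rm(i)} $\tau_j^0$ is holomorphic on $1<|a|<|z|^{-1/2}$, and $\tau^1_j=\mu_j\tau_j^0$.

{\rm(ii)} $\psi_j^\delta$ extends meromorphically to the circle $|z^\delta a^2|=1$. On the respective circles,
\begin{equation}\label{fe}
\psi^0_{-j}(1/a)=\psi_j^0(a),\qquad\psi^1_{1-j}(1/(qza))=qza^2\,\psi_j^1(a).
\end{equation}

{\rm(iii)} The poles of $\psi^\delta_j$ on this circle are simple. Each lies at a point with $z^\delta a^2q^{j+j'}=1$ for some $j'\ne j$, and $\psi_j^\delta+\psi^\delta_{j'}$ is regular there.
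\end{prop}

\begin{proof}
Bound the ranks of $G\at0$ and $G\at b$. A chain then has boundedly many terms which are not supported on fibres of $\varpi$, and $G_i$ is a quotient of $K^{-i}$. Let $\cC_\delta\subset\cA_\delta$ be defined by two lower bounds, on the degrees of the line bundle quotients of $G\at0$ and of $G\at b$. The third direct image then satisfies such a bound too. If the bounds are low enough, Lemma \ref{hall} gives $\tau^\delta=A^\cO_{\cC_\delta}A_{\cC_\delta}^{-1}$.

Let $|a|=|z|^{-\eta}$. Up to a factor depending only on the ranks, the monomial of $G$ has absolute value $|z|^\nu$. By Riemann--Roch,
\begin{equation}\label{nu}
\begin{aligned}
\nu&=(\tfrac34-\eta)\chi(G\at0)+(\tfrac14-\eta)\chi(G\at e)+2\eta\,\chi(G\at b)\\
&=(1-2\eta)\chi(G\at0)+(\eta+\tfrac14)\chi(G\at b)+(\eta-\tfrac14)\chi(G\at{b-e}).
\end{aligned}
\end{equation}
So series supported on classes of $\cC_0$ converge for $0<\eta<\frac14$. Series supported on classes of $\cC_1$ converge for $\frac14<\eta<\frac12$.

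(i) Near a singular fibre there is an exact sequence
$$0\to\cO(e)\to\cO\oplus\cO(b)\to\cO(b-e)\to0 .$$
It gives a triangle $G\at{b-e}\to G\at0\oplus G\at b\to G\at e$. Let $\mathcal U$ consist of the direct sums of sheaves $\cO_{e_l}(-1)$. The triangle shows that $G\in\cA_0$ lies in $\cA_1$ exactly when it has no nonzero quotient in $\mathcal U$. Likewise $G\in\cA_1$ lies in $\cA_0$ exactly when it has no nonzero subobject in $\mathcal U[1]$.

Use the same bounds for $\cC_0$ and $\cC_1$, and let $\cC$ be their intersection. For $G\in\cC$ we have $\Hom(G,\cO_{e_l}(-2))=0=\Hom(\cO_{e_l}[1],G)$. These are dual to the $\Ext^2$ groups which must vanish in \eqref{prod}. Hence
$$A_{\cC_0}=A_\cC A_{\mathcal U},\qquad A_{\cC_1}=A_{\mathcal U[1]}A_\cC .$$
The same holds for $A^\cO$, since $R\Gamma(\mathcal U)=0$. So $\tau^0=A^\cO_\cC A_\cC^{-1}$ converges on both annuli, and therefore also between them. Moreover $\tau^1=A_{\mathcal U[1]}\tau^0A_{\mathcal U[1]}^{-1}$, where
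$$A_{\mathcal U[1]}=\prod_l\sum_{k\ge0}\frac{(-\ka)^{k^2}(m_l/a)^k}{[GL_k]}=\Exp\Bigl(\frac{\ka\sum_lm_l}{(1-q)\,a}\Bigr).$$
This gives $\tau_j^1=\mu_j\tau_j^0$.

(ii), (iii) Put $\cW=\cV(R)(2)$ for $\delta=0$ and $\cW=\cV(R)$ for $\delta=1$. By \eqref{triple},
$$
\bigl(\chi(\iota\cE,R),\ \chi(R,\iota\cE)\bigr)=
\begin{cases}(-\chi(\cE,\cV(R)),\ 0)&(\delta=0),\\ (0,\ -\chi(\cV(R),\cE))&(\delta=1).\end{cases}
$$
Using Serre duality on $\PP^1$ when $\delta=0$, we find in both cases
$$A_{\cC_\delta}=\int_R\int_\cE q^{\hom(\cW,\cE)}\,\sX(R)\,\sX(\iota\cE).$$
Take the bound on $\cE$ much lower than that on $R$, and factor $\cW\to\cE$ through its image. This gives
$$A_{\cC_\delta}=\mathsf B\int_\cE\sX(\iota\cE),\qquad\mathsf B=\int_R\sX(R)\Quot(\cW).$$
The same computation for $A^\cO_{\cC_\delta}$ gives a series $\mathsf B^\cO$. For $\delta=0$ it has the extra factor $q^{h^0(R)}$. For $\delta=1$ it has $\cW\oplus\cO$ in place of $\cW$. Thus $\tau^\delta=\mathsf B^\cO\mathsf B^{-1}$.

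The element $\sX(R)$ satisfies the same relation \eqref{comm} as $N_\cW$. Both are monomials in $y$ and $\Theta$, so their ratio is a scalar. The degree of this scalar in $p$ is the rank of either direct image making up $R$. For $\eta=\delta/2$, that is for $|y|=1$, the expression \eqref{nu} involves only $R$. So in each degree the scalars tend to $0$, and those of nonzero torsion modules $R$ have absolute value $<1$.

By Lemma \ref{eis}, each coefficient in $p$ of $(y\Theta)^\delta\tau^\delta$ is therefore a sum of symmetric operators of bounded order and fixed parity. By $(*)$ they have a common denominator, and the sum converges on $|y|=1$. Finally \eqref{rep} gives
$$\tau^0=\sum_j\psi^0_j\,T^{-2j},\qquad y\Theta\,\tau^1=yT^{-1}\sum_j\psi_j^1\,T^{2j}.$$
Now (ii) is the relation $c_{-i}(y^{-1})=c_i(y)$, and (iii) is $(*)$.
\end{proof}

By repeated use of \eqref{fe}, every $\tau_j^\delta$ extends meromorphically to $0<|a|<\infty$. In what follows, $\Exp$ of a combination $\sum n_i\mathsf m_i$ of monomials means the product $\prod(1-\mathsf m_i)^{-n_i}$. Put
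$$a_j=(qz)^ja,\qquad\gamma_j(a)=\Exp\Bigl(\sum_{i\ge0}z^i\,\frac{q^i\sV(1/a)-\sV(q^{-j}/a)}{q-1}\Bigr).$$

\begin{prop}\label{sector}
$\DT(a)$ converges near $a=0$ and extends meromorphically to the affine line. For $j\ge0$,
$$\tau_j^1(a)=p^{j(j-1)}\,\gamma_j(a)\,\DT(a_j).$$
\end{prop}

\begin{proof}
Let $\gamma_j^\circ$ be the factor $i=0$ of $\gamma_j$, and let $w=za^2$. Rewrite \eqref{fe} using $1-t=-t(1-t^{-1})$. For $j\ge0$ it becomes
\begin{align*}
\tau^1_{-j}(1/a)&=(zp)^{2j}q^{j-2j^2}a^{-4j}\,\gamma_j^\circ(a)^{-1}\,\tau_j^1(a),\\
\tau^1_{j+1}(a)&=q^{2j^2+3j}w^{2j}\prod_{i=1}^{2j+1}(1-q^{-i}/w)(1-q^{-i-1}/w)\cdot\tau^1_{-j}(1/(qza)).
\end{align*}
By the definition of $\gamma_j$, the product over $i$ equals $\gamma_j^\circ(qza)\gamma_{j+1}(a)/\gamma_j(qza)$. Combining the two equations,
$$\tau^1_{j+1}(a)/\gamma_{j+1}(a)=p^{2j}\,\tau^1_j(qza)/\gamma_j(qza).$$
So $p^{-j(j-1)}\tau_j^1/\gamma_j$ is a meromorphic function of $a_j$ which does not depend on $j$. We identify it by letting $j\to\infty$.

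Consider a chain in $\cA_1$ of total rank $j$ with $c_1\cdot f=j(j-1)+k$, where $k<2j$. The sheaves $\cH^0(G_i)$ form a chain in $\operatorname{Coh}S$. It has the form
$$\cO,\ K^{-1},\ \dots,\ K^{1-j'},\ \cO_{Z_0}\otimes K^{-j'},\ \cO_{Z_1}\otimes K^{-j'-1},\ \dots$$
with $j'\ge j$. On $\cA_1$ the number $c_1\cdot f$ is the rank of $G\at b$, and $\cH^0(G_i)$ is a quotient of $G_i$. Hence $j'(j'-1)\le j(j-1)+k$, and so $j'=j$. The $\cH^{-1}(G_i)$ are then torsion sheaves killed by $\varpi_*$. They are pure, are supported on fibres, and have $\chi\le0$.

We have $\sX(K^{-i})=p^{2i}\Xi$. So the chain of the $\cH^0(G_i)$ has weight $p^{j(j-1)}\,\mathsf m\,\Xi^j$, where $\mathsf m$ is the weight of $(Z_i)$ in $\DT(a_j)$. Suppose that $\mathsf m$ contains $p^ka_j^n$. Its exponent of $z$ is at least $-kn/2$, because $C^2\le(C\cdot f)(C\cdot F)$ by the Hodge index theorem. Its exponents of $m_l$ are $O(n+k)$, because $F+f$ is ample. So for fixed $k$ these monomials tend to $0$ on a disc $|a_j|\le\rho_k$ which is independent of $j$.

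The $\cH^{-1}(G_i)$ multiply the weight by a monomial of absolute value at most $|m_1/a|^{n'}|z|^{-\chi'}$. Here $n'$ and $\chi'\le0$ are their total $F$-degree and Euler characteristic, and $n'>0$ unless they all vanish. Hence our coefficient of $\tau^1_j$ converges on $|z|^{j-1/4}<|a_j|\le\rho_k$. On the circle $|a_j|=\rho_k$, the terms with $n'>0$ tend to $0$ uniformly as $j\to\infty$, and $\gamma_j\to1$.

Conversely, fix the class of $(Z_i)$. Since $K^{-1}$ is $\varpi$-ample, the maps $K^{-j-i}\to\cO_{Z_i}\otimes K^{-j-i}$ are epimorphisms in $\cA_1$ for $j\gg0$. So all sequences $(Z_i)$ of this class occur. The limit is therefore $\DT(a_j)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{moduli}(ii), it suffices to treat our very general $S$.

\emph{Rationality.} We have $\tau^1_0(a)=\tau_0^1(1/a)$. Divide this by its term of degree $0$ in $p$, and use Proposition \ref{sector} and \eqref{DT}. We get $\cZ(a)=\cZ(1/a)$. So each coefficient of $\cZ-1$ is meromorphic on $\PP^1$, hence rational, and it vanishes at $0$ and $\infty$.

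By Proposition \ref{moduli}(iii), the exponents of $m_l$ in the coefficient of $p^k$ lie in $[-k/2,k/2]$. Specializing the $m_l$ shows that the coefficient of each of these finitely many monomials is rational in $a$. So the poles do not depend on the $m_l$.

\emph{Poles.} By Proposition \ref{walls}, $\tau_j^0$ is holomorphic on $|z|^{1/2}<|a|<|z|^{-1/2}$ away from $|a|=1$. There the explicit product $\tau_j^0/\cZ(a_j)$ vanishes only at points depending on the $m_l$. So the poles of $\cZ$ in the closed unit disc are among the points $a_j$ with $|z^\delta a^2|=1$ and $j\ge\delta$.

Fix such $\delta$ and $j$, and put $\phi_j=\psi_j^\delta/\cZ(a_j)$. On the circle, $\phi_j$ is a power of $p$ times a unit, divided by $\prod_{i=\delta}^{2j-1}(1-q^iz^\delta a^2)$. This accounts for the poles in Proposition \ref{walls}(iii) with $\delta-j\le j'<j$. For the other $j'$ put
$$r=j+j'-\delta,\qquad s=j'-j,\qquad a=\ep z^{-\delta/2}\ka^{-j-j'}\theta^{1/2},$$
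with $\theta^{1/2}$ near $1$. Then $rs>0$, and
$$a_j=\ep t_1^{r/2}t_2^{s/2}\theta^{1/2},\qquad a_{j'}=\ep t_1^{r/2}t_2^{-s/2}\theta^{1/2}.$$
Thus $\cZ$ has at most simple poles, at the points $a_\alpha^{\pm1}$.

\emph{Residues.} By the relative hard Lefschetz theorem, $\cZ$ is symmetric in $t_1,t_2$. So it suffices to treat $r\ge s\ge1$, which are the pairs obtained from $j'>j\ge\delta$. Proposition \ref{walls}(iii) says that
\begin{equation}\label{res}
\cZ(a_j)+(\phi_{j'}/\phi_j)\,\cZ(a_{j'})\quad\text{is regular at }\theta=1 .
\end{equation}
By Proposition \ref{sector}, $\phi_{j'}/\phi_j=(-1)^sp^{rs}(m^{1/2}/t_2)^{(1-\delta)s}\Exp(W)$, where
\begin{gather*}
W=\frac{\sV(q^{-j}/a)-\sV(q^{-j'}/a)}{(q-1)(1-z)}+\frac{z\,(\sV(a_{j'})-\sV(a_j))}{(1-z)(1-qz)}+W^\delta,\\
W^0=\frac\ka a\sum_lm_l\sum_{i=j+1}^{j'}q^{-i}-\sum_{i=2j+1}^{2j'}q^{-i}a^{-2},\qquad
W^1=\sum_{i=2j}^{2j'-1}q^iza^2 .
\end{gather*}
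At $\theta=1$ the geometric series in $z=t_1$ telescope. Writing $t^{i,h}=t_1^it_2^h$, we get
$$
W=-\sum_l\Bigl(\sum_{I,\ i>h}\ep m_lt^{i,h}+\sum_{I,\ i\ge h}\ep m_l^{-1}t^{i,h}\Bigr)
+\sum_{J,\ i>h-\delta}t^{i,h}+\sum_{J,\ i\le h-\delta}t^{-i,-h}.
$$
Here $\ep$ is part of the monomial. The only singular factor comes from $(0,0)\in J$, and this term stands for $\theta^{2\delta-1}$.

Invert the monomials in the first sum over $I$, using $I=-I$. Write each factor coming from $J$ in terms of $[t^{i,h}]$, using the involution $(i,h)\mapsto(1-i,1-h)$ of $J$. The set $J$ has $2rs-s$ points with $i>h$ and $2s$ points with $i=h$. As $\theta\to1$ we obtain
$$
\frac{\phi_{j'}}{\phi_j}\sim\frac{p^{rs}\,t^{\omega}}{\theta-1}\cdot
\frac{\prod_l\prod_I(m_l^{1/2}-\ep m_l^{-1/2}t^{i,h})}{\prod_{J\setminus\{(0,0)\}}[t^{i,h}]},
$$
$$
\omega=8\sum_{I,\ i>h}(i,h)-\sum_{J,\ i>h}(i-\tfrac12,h-\tfrac12)+\tfrac s2\,(1-2\delta,-1).
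$$

We claim that $\omega=0$. The set $J-(\frac12,\frac12)$ is the disjoint union of the blocks $(2i\pm\frac12,2h\pm\frac12)$ for $(i,h)\in I$, and such a block has sum $8(i,h)$. The part of this set where the first coordinate exceeds the second consists of the blocks with $i>h$, with one correction. For $\delta=0$ the $s$ points $(2h+\frac12,2h-\frac12)$ are added. For $\delta=1$ the $s$ points $(2h+\frac12,2h+\frac12)$ are removed. In both cases the correction changes the sum by $\frac s2(1-2\delta,-1)$, which proves the claim.

Finally, $a_j+a_j^{-1}-x_\alpha\sim\frac\ep2[t_1^rt_2^s](\theta-1)$. So \eqref{res} shows that $\cZ$, as a function of $x$, has residue $R_\alpha\cZ(a'_\alpha)$ at $x_\alpha$. Since $\cZ-1$ vanishes at $x=\infty$, partial fractions give \eqref{rec}. Iteration gives \eqref{closed}. \qed

\section{Evidences}

Put $x_L=t_L+t_L^{-1}$ and $x_R=t_R+t_R^{-1}$.

\begin{exmp}
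The coefficient of $p$ in \eqref{closed} gives
$$\sum_{\beta\cdot f=1}P_\beta Q^\beta=\frac p2\Bigl(\frac{\prod_l(m_l^{1/2}+m_l^{-1/2})}{x+x_R}-\frac{\prod_l(m_l^{1/2}-m_l^{-1/2})}{x-x_R}\Bigr).$$
This agrees with $M_\beta=|\beta|=\PP^{\beta\cdot F-1}$ for these classes of rational curves.
\end{exmp}

\begin{exmp}
Let $\mathsf e_i$ be the elementary symmetric polynomials in the $m_l+m_l^{-1}$. Let $\mathsf h_i$ be the complete symmetric polynomials in $4$, $2+t_1+t_1^{-1}$ and $2+t_2+t_2^{-1}$. The terms of order $p^2$ in \eqref{closed} combine into divided differences. The coefficients of $ap^2$ and $a^2p^2$ in $\sum P_\beta Q^\beta$ come out as
$$\mathsf e_3+\mathsf h_1\mathsf e_1\qquad\text{and}\qquad(x_L+x_R)(\mathsf e_2+\mathsf h_1)-x_R(\mathsf e_4+\mathsf h_1\mathsf e_2+\mathsf h_2).$$
The first gives $P_{e_l+F}=\mathsf h_1=x_Lx_R+8$, which is the case $g=1$ of \eqref{hst}.

The constant term of the second belongs to $\beta=F+f$. This class has degree two over the base and is not pulled back from a del Pezzo surface. In terms of spins $(j_L,j_R)$ we find
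$$H^*(M_{F+f})=(1,\tfrac32)\oplus9\,(\tfrac12,1)\oplus(\tfrac12,0)\oplus38\,(0,\tfrac12).$$
Hence $(n_0,n_1,n_2)=(-144,\,44,\,-4)$.
\end{exmp}

\end{document}
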